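\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newenvironment{proofof}[1]{\medskip\noindent{\bf Proof of #1}\quad}{\hspace*{\fill}$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\aut}{{\rm aut}}

\begin{document}
\title{Rapid mixing and uniform sampling for graphs on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The graphs embeddable in a surface $S$ form a bridge-alterable class. The general lower bounds on the probability that a random member of such a class is connected come from counting single-edge changes across a few special cuts of the class.

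Here we bound every cut. For each fixed surface, orientable or not, and each fixed edge weight, the Markov chain which adds or deletes a random edge subject to embeddability mixes in polynomial time from every initial graph. A main step is a surgery which removes the genus of an $n$-vertex graph gradually, while losing only $O(\log n)$ bits of information. This also yields an exactly uniform sampler, with polynomial expected running time, for the graphs embeddable in $S$ with any given numbers of vertices and edges.
\end{abstract}

\section{Introduction} \label{sec.intro}

A class $\cA$ of graphs is {\em bridge-addable} if it is closed under adding an edge between two components, and {\em bridge-alterable} if it is closed under deleting bridges as well. We write $\cA_n$ for the set of its members with vertex set $[n]$. Our concern is with the bridge-alterable class $\cE^S$ of simple graphs embeddable in a closed surface $S$. When $S$ is the sphere this is the class $\cP$ of planar graphs.

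McDiarmid, Steger and Welsh~\cite{msw} showed that a uniformly random graph from a bridge-addable class is connected with probability at least $e^{-1}$. The optimal bound $e^{-1/2+o(1)}$ was proved for bridge-alterable classes in~\cite{amr,kp}, was given a non-asymptotic form by McDiarmid~\cite{mcd}, and was proved in general by Chapuy and Perarnau~\cite{cp}. The argument underlying this work compares the graphs with $i$ and with $i+1$ components, by counting the single-edge changes between them.

A corresponding bound for {\em every} set of graphs and its complement amounts to rapid mixing for the following {\em edge chain} on $\Omega=\cE^S_n$. Fix $\lambda>0$. Given the current graph $G$, pick a pair $uv$ uniformly at random. If it is an edge, delete it with probability $\min\{1,1/\lambda\}$. If it is not an edge and $G+uv$ embeds in $S$, add it with probability $\min\{1,\lambda\}$. Otherwise stay at $G$. The chain is reversible, with stationary distribution
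\[ \pi(G)=\lambda^{e(G)}/Z, \qquad \mbox{where } Z=\sum_{G\in\Omega}\lambda^{e(G)} . \]
Denise, Vasconcellos and Welsh~\cite{dvw} introduced this chain in 1996, for the sphere and $\lambda=1$, in order to study the random planar graph. Its rate of convergence is recorded as unknown in~\cite{fusy,fps}.

Polynomial time samplers for planar graphs were later found by other means, by Bodirsky, Gr\"opl and Kang~\cite{bgk} and by Fusy~\cite{fusy}. They rest on exact enumeration. For other surfaces there are asymptotic formulae~\cite{cfgmn}, but we know of no earlier polynomial time sampler. Polynomial mixing has been proved for certain chains on {\em maps}, where the embedding is part of the state: see Caraceni and Stauffer~\cite{cs}, Caraceni~\cite{car}, and Gross and \v{S}arkovi\'c~\cite{gs}. Such results do not carry over to graphs, since a graph may have exponentially many embeddings.

\begin{theorem} \label{thm.mix}
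For each closed surface $S$ and each $\lambda>0$ there is a constant $c$ with the following property. Suppose that $K_n$ does not embed in $S$, and let $0<\varepsilon<\frac12$. Then, from any initial graph, the distribution of the edge chain on $\cE^S_n$ after $t\geq n^c\log(1/\varepsilon)$ steps is within total variation distance $\varepsilon$ of $\pi$.
\end{theorem}

\noindent
The condition on $K_n$ serves only to exclude periodicity. Part of the proof also gives exact sampling. Let $\cE^S_{n,m}$ be the set of graphs in $\cE^S_n$ with $m$ edges.

\begin{theorem} \label{thm.sample}
For each closed surface $S$ there is a randomised algorithm which, given $n$ and $m$ with $\cE^S_{n,m}\neq\emptyset$, returns a uniformly random member of $\cE^S_{n,m}$ in expected time polynomial in $n$. The same holds for $\cE^S_n$.
\end{theorem}

To lead one graph to another, we first make both planar by a reversible surgery, and then shrink one while growing the other. Shrinking and growing in this way is the strategy of~\cite{cs}. Slitting and sewing along leftmost geodesics is a technique from map enumeration, see Bettinelli~\cite{bet} and Bouttier and Guitter~\cite{bg}. For 3-connected planar graphs we extend the closure of Fusy, Poulalhon and Schaeffer~\cite{fps}, which Addario-Berry~\cite{ab} used to grow such graphs. In place of an exact growth rule we use the classical mountain climbing lemma.

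\section{Proof of Theorems~\ref{thm.mix} and~\ref{thm.sample}} \label{sec.proof}

The constants implied by $O(\cdot)$ depend only on $S$ and $\lambda$, and we may assume that $n$ is large. By Euler's formula, at least half the vertices of a graph in $\cE^S$ have bounded degree.

To {\em split} a vertex $v$ of a graph, take an embedding in $S$, divide the cyclic order of the edges at $v$ into two intervals (possibly empty), and replace $v$ by two non-adjacent vertices, one for each interval. The result embeds in $S$. Two graphs are {\em close} if the same graph $H$, up to isomorphism, can be obtained from each by $O(1)$ splittings, edge deletions and deletions of isolated vertices.

For close graphs the numbers of vertices and of edges differ by $O(1)$, and any two bounded graphs are close. Closeness persists if on either side we add $O(1)$ isolated vertices, or delete $O(1)$ edges or vertices of bounded degree, since we can delete the corresponding parts of $H$.

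For an unlabelled graph $F$ with $\aut(F)$ automorphisms, let
\[ \mu(F)=\frac{n!\,\lambda^{e(F)}}{Z\,\aut(F)} . \]
A {\em route} is a random finite sequence of unlabelled graphs in $\cE^S$, each with $n+O(1)$ vertices, such that consecutive terms are close and each $F$ appears with probability at most $n^{O(1)}\mu(F)$. The proof rests on three lemmas.

\begin{lemma} \label{lem.genus}
To each $G\in\Omega$ we can assign a sequence of graphs in $\cE^S$, from $G$ to a graph $\varphi(G)\in\cP_n$, with the following properties. Each term has vertex set $[n']$ for some $n'=n+O(1)$, and has $e(G)+O(1)$ edges. Consecutive terms are close. Each graph occurs in the sequences of at most $n^{O(1)}$ graphs $G$. Further, $\varphi(G)$ and $\varphi^{-1}(H)$ can be computed in polynomial time.
\end{lemma}

\begin{lemma} \label{lem.planar}
Let $G$ and $G'$ be independent random graphs in $\cP_n$, each equal to any given $H$ with probability at most $n^{O(1)}\pi(H)$. Then there is a route from $G$ to $G'$.
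\end{lemma}

For $A\subseteq\Omega$, let $\partial A$ be the set of graphs in $A$ which differ in one edge from a graph in $\Omega\setminus A$.

\begin{lemma} \label{lem.cut}
If there is a route between two independent samples from $\pi$, then
\[ \pi(A)(1-\pi(A))\leq n^{O(1)}\pi(\partial A) \quad \mbox{ for each } A\subseteq\Omega. \]
\end{lemma}

To deduce Theorem~\ref{thm.mix}, let $G$ and $G'$ be independent samples from $\pi$. Lemma~\ref{lem.genus} gives routes from them to $\varphi(G)$ and $\varphi(G')$, and Lemma~\ref{lem.planar} joins these two graphs. So by Lemma~\ref{lem.cut} the conductance of the chain is at least $n^{-O(1)}$. By the Cheeger inequality~\cite{sj}, the second eigenvalue of the transition matrix $P$ is at most $1-n^{-O(1)}$.

For the least eigenvalue, fix $q$ such that $K_q$ does not embed in $S$. From any $G$, add edges within $[q]$ until an addition is refused. This is a walk of bounded length ending in a loop. Hence, for any function $f$, the value $f(G)$ is a combination with bounded coefficients of the sums $f(H)+f(H')$ over the steps $HH'$ of the walk. Each step is used by $O(1)$ graphs $G$, so by the Cauchy--Schwarz inequality
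\[ \langle f,f\rangle_\pi\leq O(n^2)\sum_{H,H'}\pi(H)P(H,H')\bigl(f(H)+f(H')\bigr)^2=O(n^2)\,\langle f,(I+P)f\rangle_\pi . \]
Thus the absolute spectral gap is at least $n^{-O(1)}$. Since $\log(1/\pi(G))=O(n^2)$ for each $G$, Theorem~\ref{thm.mix} follows.

\medskip
To deduce Theorem~\ref{thm.sample}, take a large constant $K$, and let $\cP'$ be the set of graphs in $\cP_n$ with between $m-K$ and $m+K$ edges. Then $\cP'$ contains $\varphi(\cE^S_{n,m})$. By~\cite{bgk}, the planar graphs with given numbers of vertices and edges can be counted and sampled uniformly in polynomial time. Pick $H\in\cP'$ and $j\in[n^K]$ uniformly. Return the $j$th member of $\varphi^{-1}(H)\cap\cE^S_{n,m}$ if there is one, and otherwise try again. The output is uniform, and it remains to check that $|\cP'|\leq n^{O(1)}|\cE^S_{n,m}|$.

Extend a given $H\in\cP'$ to a plane triangulation. Free $O(1)$ vertices by repeatedly deleting a vertex of degree at most 5 and retriangulating, and use them to form the connected sum with a fixed triangulation of $S$. We obtain a triangulation of $S$ on $[n]$, which has at least $m$ edges and contains all but $O(1)$ edges of $H$. So $H$ is within $O(1)$ edge changes of a member of $\cE^S_{n,m}$, which gives the required bound. To sample from $\cE^S_n$ we argue in the same way with $\cP'=\cP_n$.

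\begin{proofof}{Lemma~\ref{lem.cut}}
Give each graph on the route exactly $n$ vertices, by adding isolated vertices or deleting vertices of bounded degree. A labelled graph arises in this way from $n^{O(1)}$ labelled graphs, so we still have a route. Erase loops, so that no graph appears twice. We shall refine the route to a walk in $\Omega$ which changes one edge at a time.

If an isolated vertex is available, we can carry out a splitting by moving the edges of one interval to it in their cyclic order, deleting each edge before adding its replacement. Each graph on the way embeds in $S$, and determines the original graph up to $n^{O(1)}$ choices.

Let $F$ and $F'$ be consecutive terms, with common graph $H$. Choose a sufficiently large bounded set of vertices of $H$ which have bounded degree and do not come from a splitting. Delete their edges in $F$ and in $F'$, and use them for the splittings. This leads $F$ and $F'$ to the same $n$-vertex graph. Label that graph uniformly at random, independently for each step of the route, and carry the labels back. We obtain a walk from a uniform labelling of $F$ to a uniform labelling of $F'$.

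Take also fresh uniform labellings of the two ends of the route; these are independent samples from $\pi$. It remains to join two independent uniform labellings of each term $F$. A uniformly random isomorphism between them is independent of the first labelling. Apply it as a product of fewer than $n$ transpositions. After each transposition we again have a uniform labelling of $F$. To transpose $a$ and $b$, delete the edges at a third vertex $c$ of bounded degree, move all edges from $a$ to $c$, then from $b$ to $a$, then from $c$ to $b$, and finally restore the deleted edges (with $a$ and $b$ exchanged).

Call all these uniform labellings {\em anchors}. Each $G\in\Omega$ is an anchor with probability at most $n^{O(1)}\pi(G)$. Each graph on the walk determines an anchor up to $n^{O(1)}$ choices, and has the same number of edges up to $O(1)$. So each $G$ is visited with probability at most $n^{O(1)}\pi(G)$. With probability $\pi(A)(1-\pi(A))$ the walk starts in $A$ and ends outside it, and then it visits $\partial A$.
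\end{proofof}

\section{Proof of Lemma~\ref{lem.genus}} \label{sec.genus}

We begin with three facts which will also be used later.

A {\em two-pole graph} is a graph drawn in a disc, with an ordered pair of vertices, its {\em poles}, on the boundary. To {\em decorate} a graph is to replace some edges by two-pole graphs, and to attach rooted planar graphs at some vertices. Let $F$ and $F'$ be close, with common graph $H$. The edges of $H$, and the vertices of $H$ which come from no splitting, {\em match} all but $O(1)$ edges and vertices of $F$ with edges and vertices of $F'$.

\medskip\noindent
{\bf (F1)} {\em Decorate $F$ and $F'$ with the same collection of graphs, apart from $O(1)$ bounded ones, so that all but $O(1)$ matched pairs are decorated identically. Then the results are close. Replacing one decoration by a close one also gives a close graph.}

\smallskip
Indeed, a decoration can be detached by at most two splittings. Detach the exceptional ones, delete the extra bounded ones, and perform the operations which lead to $H$. For the second statement, detach the decoration and operate on it alone.

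\medskip
For a map $M$ on a surface, the quadrangulation $Q(M)$ has a black vertex for each vertex of $M$, a white vertex for each face, and an edge for each corner. Its faces correspond to the edges of $M$, and each quadrangulation with a proper black and white colouring arises in this way. Call it {\em irreducible} if it is simple, has more than five vertices, and each 4-cycle bounds a face. This holds if and only if $M$ is {\em polyhedral}, that is, simple and 3-connected, and of face-width at least 3 if the surface is not the sphere. The face-width of $M$ is half the least length of a non-contractible cycle in $Q(M)$. See Section~5.5 of~\cite{mt}.

\medskip\noindent
{\bf (F2)} {\em If $Q(M)$ and $Q(M')$ are made from the same coloured quadrangles with the same pairs of sides glued, up to $O(1)$ exceptions, then $M$ and $M'$ are close, and the common quadrangles give matched edges.}

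\smallskip
To see this, split the black vertices at the exceptional gluings, and delete the edges belonging to exceptional quadrangles together with their ends. What remains depends only on the common gluings.

\medskip
To {\em cap} a face bounded by a cycle $a_1\ldots a_{2p}$, where $p\geq3$, we insert a cycle $b_1\ldots b_{2p}$, the edges $a_ib_i$, and a vertex adjacent to alternate $b_i$.

\medskip\noindent
{\bf (F3)} {\em When a face of a simple map is capped, each new 4-cycle bounds a face.}

\smallskip
This is clear for a cycle on new vertices only. Any other new 4-cycle uses two edges $a_ib_i$ and $a_jb_j$ with $b_i$ adjacent to $b_j$, and so it too bounds a face.

\medskip\noindent
{\bf Rounds.} We keep the current graph embedded in a possibly disconnected surface $\Sigma$, which initially is $S$. Each round ends by cutting $\Sigma$ along a non-contractible simple closed curve and filling the holes with discs. A drawing in $\Sigma$ may be moved off these discs, and so gives a drawing in $S$. Each round decreases the sum of the squares of the Euler genera of the components. Hence after $O(1)$ rounds the graph is planar. We then delete $O(1)$ vertices of degree at most 5, and relabel in order, to obtain $\varphi(G)$.

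It suffices now to describe one round. Let $G$ denote its initial graph, and let $S_1$ be a component of $\Sigma$ other than a sphere. Suppose first that some non-contractible simple closed curve in $S_1$ meets $G$ in at most five points, all of them vertices. Split these vertices along the curve, and cut. We can recover $G$ by identifying $O(1)$ pairs of vertices.

Otherwise the face-width $R$ in $S_1$ is at least 6. By a theorem of Robertson and Vitray~\cite{rv} (see also~\cite{mt}), the part of $G$ in $S_1$ then consists of planar components and a decorated polyhedral map $M$ on $S_1$ of face-width $R$. We assign each component of $G-V(M)$ with one neighbour in $M$ to that vertex, and each with two neighbours to the edge joining them. We shall change $M$ gradually until the first case applies.

\medskip\noindent
{\bf The surgery.} Let $C$ be a shortest non-contractible cycle in $Q=Q(M)$. It has length $2R$, and by minimality distances along $C$ are distances in $Q$. Let $o$ and $o'$ be opposite vertices of $C$. The {\em level} of a vertex is its distance from $o$. Choose a local orientation at $o$, and carry it along both halves of $C$.

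Direct each half from $o'$ to $o$. Keep its first edge, and replace the rest by the path which always takes the leftmost edge to a lower level. The old and new portions form a closed walk of length $2R-2$, which is contractible. So the new halves are homotopic to the old ones, and again form a shortest non-contractible cycle. Call them $P$ and $P'$, and let $p_i$ and $p'_i$ be their vertices at level $i$. By construction,
\begin{equation} \label{eqn.left}
\mbox{no descending edge leaves an inner vertex of $P$ or $P'$ on the left.}
\end{equation}

Let $3\leq t\leq R-3$. Slit $Q$ along the path $p_t\ldots p_1\,o\,p'_1\ldots p'_t$, and call the result $Q^\circ$. One side of the slit consists of the left bank of $P$ and the right bank of $P'$. The other consists of the right bank of $P$ and the left bank of $P'$. Fold each side at its copy of $o$, and sew its two banks together from level 3 to level $t$.

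This creates two {\em seams}, which meet only in the vertex $z$ formed from $p_t$ and $p'_t$. It also leaves two hexagonal holes. Cap them, and call the resulting quadrangulation $Q_t$. We have only collapsed parts of the disc opened by the slit, so $Q_t$ still lies on $S_1$, and the unslit part of $P\cup P'$ has become a non-contractible cycle of length $2(R-t)$.

\medskip\noindent
{\bf $Q_t$ is irreducible.} By (F3) it suffices to show that, before capping, each cycle of length at most 4 bounds a quadrangle.

This is true in $Q^\circ$. A path of length two between the copies of a vertex must go round an end of the slit, and the slit has length at least 6. So a short cycle cannot contain both copies of a vertex. It therefore projects to a cycle of $Q$, which bounds a face. Its edges off the slit determine which copies of its other edges it uses, so it bounds the same face in $Q^\circ$.

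Now let $\Gamma$ be a short cycle which meets the seams. It consists of seam edges and {\em ears}, where an ear is a path of non-seam edges which meets the seams just in its ends. For $3\leq i,j\leq t$ the distance in $Q$ from $p_i$ to $p'_j$ is at least 6. So each ear has both ends on banks of $P$, or both on banks of $P'$. If all the ears are of one kind, then $\Gamma$ lifts to a cycle in $Q^\circ$ and we are done.

Each ear has length at least 2, since $P$ and $P'$ are shortest paths in a simple graph. So in the remaining case $\Gamma$ consists of one ear of each kind, both joining levels $i$ and $i+2$ for some $i<t$. In $Q$, each of these ears forms a 4-cycle, and hence a face, with two edges of its path. By~(\ref{eqn.left}) both faces lie on the right. Thus the lower ends of the ears are the right copies of $p_i$ and $p'_i$. These lie on different seams, a contradiction.

\medskip\noindent
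{\bf The sequence.} Let $M_t$ be the polyhedral map with quadrangulation $Q_t$, and decorate it as follows. Each quadrangle of $Q$ keeps its two-pole graph, and the quadrangles of the caps give ordinary edges. Each black vertex off the slit keeps its label and its decoration. For $3\leq i<t$, a black vertex $p_i$ or $p'_i$ passes these to the seam vertex containing its left copy. The other $O(1)$ labels and decorations go to distinct remaining black vertices, and any further black vertices get new labels. Together with the rest of $G$, this gives a simple graph $G_t$.

By (F1) and (F2), consecutive terms of $G,G_3,G_4,\ldots,G_{R-3}$ are close. The numbers of vertices and edges stay within $O(1)$ of those of $G$. Also $Q_{R-3}$ has a non-contractible 6-cycle, so the first case applies to $G_{R-3}$ and ends the round.

It remains to recover $G$ from the abstract graph $G_t$. The graph of $M_t$ is one of the $O(n)$ 3-connected components in the Tutte decompositions of the blocks of $G_t$, and it determines the decorations. By a theorem of Mohar and Robertson~\cite{mr}, a 3-connected graph has $O(1)$ polyhedral embeddings in a fixed surface. So there are $O(n)$ choices for $Q_t$.

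There are $n^{O(1)}$ choices for the caps, the two copies of $o$, and the first edge of each seam at $z$ together with a local orientation. Once the caps are removed, the level of each vertex is its distance from the nearer copy of $o$, since every other vertex still has a descending edge. Each seam has on its left the left side of $P$ or of $P'$. So by~(\ref{eqn.left}) it is the leftmost descending path from its first edge to level 3. We can therefore undo the sewing, and there are only $O(1)$ ways to replace the exceptional labels and decorations. Thus $G_t$ determines $G$ up to $n^{O(1)}$ choices.

Finally, an embedding in a fixed surface~\cite{mohar}, a shortest non-contractible cycle~\cite{mt}, and the list of all polyhedral embeddings in a fixed surface~\cite{km} can each be found in polynomial time. So we can compute $\varphi$. We can also list polynomially many candidates for the members of $\varphi^{-1}(H)$ and test each of them. \hspace*{\fill}$\Box$

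\section{Proof of Lemma~\ref{lem.planar}} \label{sec.planar}

A {\em weighted class} is a countable set of objects $x$ with weights $w(x)>0$ of finite sum. Each object has a {\em picture}, which is a plane multigraph with one pole or two poles. Some of its edges may be {\em open}, and these are directed. The size $|x|$ is the number of vertices and edges in the picture. Objects are close if their pictures are close in the sphere, where we ignore the poles but respect the open edges and their directions.

The class is {\em dismantlable} if each object $x$ starts a finite sequence $\gamma(x)$ of objects such that:
\begin{itemize}
\item[(D1)] consecutive terms are close, and the last term has bounded size;
\item[(D2)] in each term, the numbers of vertices, of open edges and of other edges exceed those in $x$ by at most $O(1)$;
\item[(D3)] for each object $y$ and each $N\geq2$, the objects $x$ with $|x|\leq N$ and $y\in\gamma(x)$ have total weight at most $N^{O(1)}w(y)$.
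\end{itemize}
We may assume that $\gamma(x)$ has no repeated terms. Note that the size need not decrease monotonically along it.

The {\em slots} of an object are its open edges, or, where we say so, its vertices other than the pole. Given a numbering of the slots of $x$, we can number the slots of each term of $\gamma(x)$ as $1,2,\ldots$ so that at each step all but $O(1)$ matched slots keep their numbers. We simply keep each number which is still in range.

We need four further lemmas. The first is a form of the mountain climbing lemma, see for example~\cite{gpy}.

\begin{lemma} \label{lem.climb}
Let $f_0,\ldots,f_a$ and $g_0,\ldots,g_b$ be sequences in $[-K,h+K]$ with steps of size at most $K$. Suppose that $f_0,g_0\geq h-K$ and $f_a,g_b\leq K$. Then there is a path of pairs $(i,j)$ from $(0,0)$ to $(a,b)$, changing one coordinate by $\pm1$ at each step, on which $|f_i-g_j|\leq2K$.
\end{lemma}

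Let $\cY$ be a class of two-pole objects, each with at least one edge. An object of $\cX\circ\cY$ is an object $x\in\cX$ with its open edges replaced by objects $y_1,\ldots,y_s\in\cY$. Its weight is $w(x)\prod_j\bigl(w(y_j)/w(\cY)\bigr)$.

\begin{lemma} \label{lem.sub}
If $\cX$ and $\cY$ are dismantlable, then so is $\cX\circ\cY$. If $\cY$ has a weight-preserving involution which exchanges the poles, then directions may be ignored in the hypothesis on $\cX$.
\end{lemma}

Next let $\Phi$ be a class whose objects we call {\em nodes}. Either each node has two poles and at least one other vertex, and its slots are its open edges; or each node has one pole, and its slots are its other vertices. Let $d(\phi)$ be the number of slots of $\phi$, and suppose that some node has no slots and some node has at least two.

A {\em $\Phi$-tree} is a finite rooted tree of nodes with one child in each slot. Its picture is formed by substituting each child into its slot. Given numbers $u(\phi)>0$, the weight of a tree is the product of $u$ over its nodes.

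\begin{lemma} \label{lem.tree}
Suppose that the $\Phi$-trees have finite total weight $z$, and that $\Phi$ is dismantlable with the weights $u(\phi)z^{d(\phi)}$. Then the class of $\Phi$-trees is dismantlable.
\end{lemma}

Finally, for $\xi,\eta>0$ let $\cM$ be the class of rooted 3-connected planar maps. The picture of a map is obtained by deleting the root edge, whose ends become the poles, and making the other edges open. A picture with $v$ vertices and $e$ edges has weight $\frac12\xi^{v-2}\eta^e$.

\begin{lemma} \label{lem.three}
If $\cM$ has finite total weight, then it is dismantlable when directions are ignored.
\end{lemma}

We first deduce Lemma~\ref{lem.planar} from these lemmas. Lemma~\ref{lem.three} is proved in the next section.

\begin{proofof}{Lemma~\ref{lem.planar}}
By Gim\'enez and Noy~\cite{gn}, there is $\rho=\rho(\lambda)>0$ such that
\begin{equation} \label{eqn.gn}
\sum_{H\in\cP_n\ {\rm connected}}\lambda^{e(H)}=\Theta(n^{-7/2}\rho^{-n}n!).
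\end{equation}
Give an unlabelled rooted connected planar graph the weight $\rho^v\lambda^e/\aut$, where here and below automorphisms must fix roots and poles. By~(\ref{eqn.gn}) the total weight $\xi$ is finite. We shall build a dismantlable class which represents these graphs.

Give a vertex-rooted planar block the weight $\xi^{v-1}\lambda^e/\aut$, and let $\beta$ be the total. The block decomposition gives $\xi=\rho e^\beta$, so $\beta$ is finite. A {\em network} is a simple two-pole graph which is a single edge or becomes 2-connected when its poles are joined. Give it the weight $\xi^{v-2}\lambda^e/\aut$. Since a planar block has at most $3v$ edges, the total weight $\eta$ of the networks is finite.

We use Trakhtenbrot's decomposition, see~\cite{walsh,gn}. Each network other than the single edge is, in a unique way, exactly one of the following:
\begin{itemize}
\item a series composition of at least two non-series networks;
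\item a parallel composition of at least two non-parallel networks;
\item a 3-connected planar graph with its root edge deleted and its other edges replaced by networks.
\end{itemize}
Let $\zeta$ be the total weight of the networks of the first and third kinds, so that $\eta=(1+\lambda)e^\zeta-1$.

A {\em bundle} consists of two poles joined by a list of $k$ open edges, each directed either way, and by $\epsilon\in\{0,1\}$ other edges, where $k+\epsilon\geq1$. Its weight is $\lambda^\epsilon(\zeta/2)^k/k!$. Let $\cD$ be the class of bundles, and let $\cD'$ omit those with $(k,\epsilon)=(1,0)$. Put $\cH=\cM\circ\cD$. Let $\cL$ be the class of directed paths with $k\geq2$ open edges, with weights $\xi^{k-1}w(\cD'\cup\cH)^k$, and put
\[ \Phi_1=\cH\,\cup\,\bigl(\cL\circ(\cD'\cup\cH)\bigr). \]
Obtain $u$ by removing the factor $\zeta$ for each open edge. By the decomposition and Whitney's uniqueness theorem, the pictures of the $\Phi_1$-trees are the networks of the first and third kinds, and the weight of such a network is the total weight of the trees which picture it. In particular all these classes have finite weight.

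Bundles and paths are dismantled by repeatedly removing the last open edge. So by Lemmas~\ref{lem.three}, \ref{lem.sub} and~\ref{lem.tree}, the $\Phi_1$-trees are dismantlable.

Substituting these trees into the bundles with $\epsilon=1$ gives the blocks rooted at a directed edge. Divide each weight by the degree of the first pole. This preserves (D3), and the class now represents the vertex-rooted blocks, up to a constant factor in the weights. Substitute it into the stars with $k\geq0$ open edges directed away from a pole, with weights $\rho\beta^k/k!$. The stars are dismantled in the same way as the bundles, so we obtain a dismantlable class $\Phi_2$. Take the vertices other than the pole as its slots, and remove their factors $\xi$ to obtain $u$.

By the block decomposition, the $\Phi_2$-trees which picture a given unrooted connected planar graph $F$ have total weight
\begin{equation} \label{eqn.code}
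v(F)\,\rho^{v(F)}\lambda^{e(F)}/\aut(F).
\end{equation}
By Lemma~\ref{lem.tree}, the $\Phi_2$-trees are dismantlable.

\smallskip
We can now construct the route. First make $G$ connected by adding uniformly random bridges one at a time. Here we use the count behind the connectivity bound in~\cite{msw}. A graph with $i$ components has at most $n-i$ bridges, and at least $i(n-i)$ bridges can be added to a graph with $i+1$ components. Let $q_i$ be the maximum, over graphs $H$ with $i$ components, of the probability of visiting $H$ divided by $\pi(H)$. Then
\[ q_i\leq n^{O(1)}+\frac{q_{i+1}}{\lambda i}, \]
and so each $q_i$ is at most $e^{1/\lambda}n^{O(1)}$.

Among the $\Phi_2$-trees which picture the resulting connected graph, choose $x$ with probability proportional to its weight. Obtain $x'$ from $G'$ in the same way, independently. Let $\theta=n!\rho^{-n}/Z$. By~(\ref{eqn.gn}) we have $\theta\leq n^{O(1)}$, and by~(\ref{eqn.code}) each value of $x$ has probability at most $n^{O(1)}\theta w(x)$.

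Apply Lemma~\ref{lem.climb}, with $h=n$, to the numbers $v(y)$ as $y$ runs through $\gamma(x)$, and the numbers $n-v(y')$ as $y'$ runs backwards through $\gamma(x')$. Along the resulting path, take the disjoint union of the pictures of $y$ and $y'$. These unions are planar and have $n+O(1)$ vertices. Consecutive ones are close, and the first and last are close to the pictures of $x$ and $x'$.

By independence and (D3), a pair $(y,y')$ occurs with probability at most $n^{O(1)}\theta^2w(y)w(y')$. By~(\ref{eqn.code}), the sum of $w(y)w(y')$ over the pairs with a given union $F$ is at most $n^{O(1)}\mu(F)/\theta$. Hence $F$ appears with probability at most $n^{O(1)}\mu(F)$, as required.
\end{proofof}

\begin{proofof}{Lemma~\ref{lem.climb}}
Call $(i,j)$ {\em high} if $f_i-g_j>2K$, and {\em low} if $f_i-g_j<-2K$. If there is no path as claimed, then by planar duality there is a path of high and low points, with diagonal steps allowed, from the sides $\{i=0\}\cup\{j=b\}$ of the rectangle to the sides $\{i=a\}\cup\{j=0\}$. Its first point cannot be low and its last cannot be high. But a step changes $f_i-g_j$ by at most $2K$, so it cannot lead from a high point to a low one.
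\end{proofof}

\begin{proofof}{Lemma~\ref{lem.sub}}
We may assume that $w(\cY)=1$. Fix one object of $\cY$ as a {\em filler}. Given $(x;y_1,\ldots,y_s)$, let $\gamma(x)=(x_0,x_1,\ldots)$, with the slots numbered as above. At stage $i$, slot $j$ of $x_i$ holds $y_j$ if $j\leq s$, and holds the filler otherwise. By (D2) there are $O(1)$ fillers.

To pass to stage $i+1$, first take in decreasing order the $O(1)$ numbers $j\leq s$ which are about to disappear. For each, run through $\gamma(y_j)$ in slot $j$, and then put the filler there. Next change $x_i$ to $x_{i+1}$, with fillers in any slots whose numbers are new. Then take in increasing order the numbers $j\leq s$ which have appeared, and rebuild $y_j$ by running $\gamma(y_j)$ backwards. At the end of $\gamma(x)$, dismantle the $O(1)$ remaining contents. Now (D1) follows from (F1), and (D2) follows by adding over the parts.

For (D3), fix a target object with outer part $x'$, and fix $x$ with $x'\in\gamma(x)$. This determines the stage. If the target is visited, then for one of $O(1)$ values of $k$ its first $k-1$ slots hold $y_1,\ldots,y_{k-1}$, slot $k$ holds a term of $\gamma(y_k)$, and the $O(1)$ later slots hold fillers. (We allow $k=0$, when there are only fillers.) Summing over $y_{k+1},\ldots,y_s$ contributes at most 1. Summing over $y_k$ and then over $x$, using (D3) each time, gives at most $N^{O(1)}$ times the weight of the target.

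For the last statement, apply the involution to the content of a matched slot whenever its direction changes. Which slots are affected depends only on $x$ and the stage, so the count is unchanged.
\end{proofof}

We shall use cyclic words of brackets, matched by repeatedly cancelling adjacent pairs \texttt{()}. The {\em height} of a word is the number of opening brackets less the number of closing ones.

\medskip\noindent
{\bf (F4)} {\em If a bounded factor of a cyclic word is replaced by a bounded factor of the same height, then only $O(1)$ brackets change partners.}

\smallskip
Indeed, the replacement can be made by inserting and deleting $O(1)$ adjacent pairs \texttt{()} and \texttt{)(}, and each such step affects at most two other brackets.

\begin{proofof}{Lemma~\ref{lem.tree}}
Let $p(\phi)=u(\phi)z^{d(\phi)-1}$. Decomposing at the root shows that $\sum_\phi p(\phi)=1$, and the weight of a tree is $z$ times the product of $p$ over its nodes.

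Order the slots of each node, and write the node as a closing bracket followed by one opening bracket for each slot. By the cycle lemma, the trees correspond bijectively to the cyclic lists of nodes of total height $-1$. The matching of the brackets pairs each slot with its child, and the unmatched bracket marks the root.

Let $\phi_1,\ldots,\phi_m$ be the list of a tree $T$, starting at the root, and let $s_i$ be the height of its first $i$ nodes. Then $s_0=0$, $s_m=-1$, and $s_i\geq0$ for $i<m$. Choose $k$ so that $h=s_k$ is maximal. Reduce the list $\phi_1,\ldots,\phi_k$ to nothing by repeatedly dismantling its first node and then dropping it. Reduce $\phi_{k+1},\ldots,\phi_m$ in the same way, working from its last node. While a node is being dismantled, order its slots by their numbers, starting from the side which faces the rest of its list.

By (D2), the heights of the first lists, and the negatives of the heights of the second, stay within $O(1)$ of the interval $[0,h]$. They run from $h$ and $h+1$ respectively to 0, in bounded steps. By Lemma~\ref{lem.climb} we can therefore run the two reductions together, going backwards at times, so that the total height stays bounded.

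At each step, concatenate the two lists, and append $O(1)$ {\em padding} nodes to make the height $-1$. For these we use copies of a fixed node with no slots and of a fixed node with at least two, and initially we use none. Reading the lists cyclically gives a sequence of trees from $T$ to a bounded tree. Property (D2) follows by adding over the nodes.

At each step one node changes to a close one, or a bounded node is dropped or restored. The word changes only in a bounded factor around the padding, and its total height stays the same. So by (F4) only $O(1)$ links between slots and children change. In both trees, cut the links which change, those at added or dropped nodes, and those above the changing node and at its unmatched slots. This takes $O(1)$ splittings. The pieces are the same for the two trees, apart from bounded ones and the piece rooted at the changing node, to which (F1) applies. This proves (D1).

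For (D3), note that a tree of size at most $N$ has at most $N$ nodes, each of size $O(N)$. Fix a target tree $T'$. There are $N^{O(1)}$ ways to specify its padding nodes, its at most two partly dismantled nodes $\phi'$ and $\psi'$, and the numbers of nodes dropped from the two lists. Now choose the original nodes $\phi$ and $\psi$, with $\phi'\in\gamma(\phi)$ and $\psi'\in\gamma(\psi)$. These determine the orders of the slots in $\phi'$ and $\psi'$, hence the cyclic list of $T'$, and hence the untouched part of the list of $T$. The sum over the dropped nodes is at most 1, and the sum over $\phi$ and $\psi$ is at most $N^{O(1)}p(\phi')p(\psi')$. Since the padding affects weights only by a bounded factor, the total is at most $N^{O(1)}w(T')$.
\end{proofof}

For a finite set $\Phi$ this proof needs no pictures: we take $\gamma(\phi)=(\phi)$ and measure size by the number of nodes. Then (D3) holds, consecutive trees differ in $O(1)$ nodes and $O(1)$ links, and the number of nodes of each kind never exceeds its initial value by more than $O(1)$.

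\section{Proof of Lemma~\ref{lem.three}} \label{sec.three}

We encode maps by trees. Moving a subtree can change the map drastically, so we allow the trees a bounded number of extra half-edges, which let us make such a move gradually.

A {\em blossoming tree} is a plane tree whose vertices are properly coloured black and white and may carry dangling half-edges, called {\em stems}. We require each vertex to have degree at least 3, counting stems. The {\em excess} is $r=\sum_v(\deg v-3)$, and it will always be $O(1)$. The trees of excess 0 are {\em binary}.

Walk round the tree with the outer face on the right, passing stems and edge-sides. Whenever a stem is followed by three edge-sides, extend it to close a quadrangle with them; its outer side is then a new edge-side. Twice the number of stems, less the number of edge-sides, remains equal to $6+2r$. So when no more such steps are possible, the remaining stems can be joined to a surrounding $(6+2r)$-cycle so as to form quadrangles, which we call {\em boundary faces}. The result is the {\em closure} of the tree.

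By the main theorem of~\cite{fps}, closure is a bijection from uncoloured binary trees to the quadrangular dissections of a hexagon which have an inner vertex and no non-facial 4-cycle. In particular, deleting an edge from an irreducible quadrangulation of the sphere leaves the closure of a binary tree.

For a blossoming tree $T$, cap the outer face of its closure, and let $M(T)$ be the map with the resulting coloured quadrangulation. Up to $O(1)$, it has as many vertices as $T$ has black vertices, and as many edges as $T$ has vertices. The first part of the next proof follows~\cite{fps}.

\begin{lemma} \label{lem.closure}
The map $M(T)$ is 3-connected, and a map with $N$ edges equals $M(T)$ for at most $N^{O(1)}$ trees $T$.
\end{lemma}

\begin{proof}
Take a cycle of length $c\in\{2,4\}$ in the closure, with $k$ vertices strictly inside it. By Euler's formula there are $2k+c/2-2$ edges strictly inside. If $k\geq1$, then the inside vertices have at least $3k$ half-edges in $T$, and at most $k-1$ edges contain two of these. This gives at least $2k+1$ inside edges, which is too many. So $k=0$ and the cycle bounds a face. By (F3) the capped closure is irreducible.

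There are $N^{O(1)}$ choices for the cap, and for the degrees in $T$ of the vertices, since all but $O(1)$ of these degrees are 3. Fix these choices. Each inner face $q$ of the closure has its own stem, namely the one which it follows in the walk. Call the far end of this stem the {\em tip} of $q$. Going clockwise round $q$, its stem is the edge just after its tip. The number of faces with a given tip is determined by the degrees. Let the {\em successor} of $q$ be the face on the other side of its stem. This is a face closed later than $q$, or a boundary face, and the boundary faces succeed one another cyclically. So by taking successors from any face we reach every boundary face.

Fix also the tip of one inner face $q_0$ which has a side on the outer cycle. Suppose that distinct trees $T$ and $T'$ agree with all our choices. Across each face whose two tips differ, draw an arc from its tip for $T$ to its tip for $T'$. Each vertex has equal indegree and outdegree, so some of the arcs form a directed simple closed curve. In each face crossed, the stem for $T$ lies to the left of the curve and the stem for $T'$ to the right. Thus for one of the trees all these stems lie inside the curve. For that tree, the set of faces which are crossed by or lie inside the curve is closed under taking successors. But it does not contain the boundary face $q_0$, a contradiction.
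\end{proof}

Call two blossoming trees {\em related} if they can be reduced to the same coloured plane forest by deleting $O(1)$ stems, edges and vertices. A tree with $N\geq 2$ vertices is related to $N^{O(1)}$ trees.

\begin{lemma} \label{lem.slide}
If $T$ and $T'$ are related, then they are joined by a sequence of blossoming trees, each related to $T$, in which consecutive trees have close maps.
\end{lemma}

\begin{proof}
Form a cyclic word by walking round the tree, writing \texttt{)} for each edge-side and \texttt{)(((} for each stem. The four brackets of a stem stand for the four sides of its quadrangle. The closure glues the sides with matched brackets, and the unmatched brackets form the outer cycle.

Call a change of the tree {\em local} if it replaces $O(1)$ bounded stretches of the walk by bounded stretches, and keeps the other stems and edge-sides, with their colours. If each stretch keeps its height, then the two maps are close by (F4) and (F2). We build up the required changes from these.

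First, we can add a stem at any corner. Choose a stem with an unmatched bracket, and put a new stem just after it. For the word, this amounts to inserting \texttt{((} beside an unmatched bracket, which changes no pair, and then making a bounded replacement of equal height. So the maps are close. Now move the new stem to the desired corner, one corner at a time. Reversing this process, we can remove a stem from any vertex of degree at least 4.

Second, we can make any local change in which the height of each stretch changes by an even number. Since a stem has height 2, we just add stems to the old or the new stretch to equalise the heights. In particular, we can attach a new vertex carrying two stems.

Third, suppose that deleting an edge $e$ leaves two blossoming trees. We can replace $e$ by any other edge which joins oppositely coloured corners of these two trees. To do so, slide the ends of $e$ round the two trees, a bounded distance at a time, keeping their colours opposite. This is possible since degrees are bounded: if the ends must exchange colours then first move both to nearby corners of the other colour, and afterwards move each end through the corners of its own colour. Each slide is a local change in the two stretches containing the sides of $e$. The two ends together pass an even number of edge-sides, so both heights change by even numbers.

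Now let $F$ be the common forest of $T$ and $T'$. By attaching new vertices, we may assume that no vertices are deleted in forming $F$. By adding and removing stems, we may assume that no stems are deleted, and that each component of $F$ is a blossoming tree. Then each of $T$ and $T'$ consists of $F$ and $O(1)$ further edges. By the exchange property of spanning trees, $O(1)$ replacements of the third kind turn $T$ into $T'$. Each tree on the way has bounded excess and is related to $T$.
\end{proof}

We can now complete the proof of Lemma~\ref{lem.three}. Give each black vertex of a tree the weight $\xi\eta$ and each white vertex the weight $\eta$. Then $T$ and $M(T)$ have the same weight up to a bounded factor.

Call a binary tree {\em planted} if it is rooted at a stem of a black vertex. Grouping each black vertex with its children shows that the planted trees are the $\Phi$-trees for a finite set $\Phi$. We claim that their total weight is finite. By Lemma~\ref{lem.closure} and the hypothesis on $\cM$, those with at most $N$ vertices have total weight $N^{O(1)}$. So if each vertex weight is multiplied by $s<1$, the total weight $U$ is finite. Also
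\[ U=s\xi\eta\bigl(1+s\eta(1+U)^2\bigr)^2\geq s^3\xi\eta^3U^4, \]
so $U$ stays bounded as $s\to1$. This proves the claim.

Given $M\in\cM$, delete an edge of $Q(M)$ to obtain the closure of a binary tree $T$. By (F2), $M$ is close to $M(T)$. Replace a stem of $T$ by a new black vertex if necessary, and plant the result to obtain $T_0$. The remark after the proof of Lemma~\ref{lem.tree} gives a sequence $T_0,T_1,\ldots$ which ends in a bounded tree, and consecutive terms of $T,T_0,T_1,\ldots$ are related. Fill in each step by Lemma~\ref{lem.slide}. Let $\gamma(M)$ consist of $M$ followed by the maps of all these trees, rooted arbitrarily.

Properties (D1) and (D2) hold by construction. For (D3), a target map comes from $N^{O(1)}$ blossoming trees, and each of these is related to $N^{O(1)}$ planted trees. Each planted tree is reached from trees $T_0$ whose total weight is at most $N^{O(1)}$ times its own. Finally, each $T_0$ comes from $N^{O(1)}$ maps $M$. The correspondences between maps and trees, and between related trees, preserve weights up to bounded factors. So (D3) holds. \hspace*{\fill}$\Box$

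\section{Concluding Remarks} \label{sec.concl}

We have not tried to optimise the exponent $c$ in Theorem~\ref{thm.mix}. The value given by our proof is large, and grows with the genus because every route passes through the planar graphs. Is there a bound $O(n^c)$ in which $c$ does not depend on the surface?

Bridge-alterability is enough for the connectivity bounds, but it is not enough for rapid mixing, even in a minor-closed class. Take $\lambda=1$, and consider the graphs which become forests on deleting a suitable vertex. Let $A_i$ be the set of graphs on $[n]$ for which vertex $i$ is suitable, and let $f_n$ be the number of forests on $[n]$. Then $|A_i|=2^{n-1}f_{n-1}$.

If $G\in A_i\cap A_j$ with $i\neq j$, then each tree $T$ of $G-\{i,j\}$ has at most one edge to each of $i$ and $j$. So it can be attached in at most $(1+|T|)^2\leq5\cdot(3/2)^{|T|}$ ways. The bridge count in Section~\ref{sec.planar} shows that at most a proportion $1/k!$ of forests have $k+1$ components. Hence $|A_i\cap A_j|=O((3/2)^nf_{n-2})$. Each graph in $\partial A_1$ lies in some other $A_j$, so the conductance of the edge chain is $O(n(3/4)^n)$.

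This class is not closed under disjoint unions, so one graph cannot be grown beside another. Perhaps that is the only obstacle.

\begin{conjecture}
Let $\cA$ be a proper minor-closed class which is closed under disjoint unions. Then the edge chain on $\cA_n$ mixes in polynomial time.
\end{conjecture}

\end{document}
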